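# Distributed Algorithms for Multicommodity Routing on Graphs at Critical Load

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study routing and load balancing on a time-varying graph whose links and traffic are chosen by an adversary. The adversary may use the full capacity of the network. Its only restriction is that some schedule, chosen with hindsight, keeps every buffer below $B$. In this regime, local balancing (back-pressure) was known to be stable for one destination, for at most two job types, and for constant traffic. We prove that it is stable for any number of commodities. The proof treats the backlog as an aggregate that agents know only up to a bounded error, so it also covers agents who must track the backlog by exchanging estimates. With $n$ nodes, $C$ commodities and polynomially many links, the buffers stay below $B\,2^{O(nC)}$. We then show that every online algorithm needs buffers of size $B\,2^{\Omega(n)}$, even on a fixed network with two commodities.

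## 1 Introduction

A network is critically loaded when its traffic can be carried, but with no capacity to spare. In adversarial queueing models [14], a routing rule is called *stable* if its buffers remain bounded over time. The basic adaptive rule is local balancing, also known as back-pressure or Max-Weight [1, 11, 21]. Under this rule, each link forwards a packet of the commodity whose buffer height drops most across it.

If the adversary leaves a positive fraction of the capacity unused, local balancing is stable for any number of commodities, on fixed networks [2] and on dynamic ones [6]. At critical load, stability has been proved in three cases:

- routing to a single destination [9, 10];
- load balancing with one or two job types [9], which answered a question from [18];
- constant-rate traffic on a fixed network [6].

These papers leave open the general case of adversarial multicommodity traffic at critical load. To our knowledge it has remained open. There are two obstacles. Without spare capacity, nothing pays for the second-order terms of the usual potential functions. Moreover, cuts do not characterize multicommodity feasibility, so the cut invariants of [9] are unavailable. We settle the general case with two results.

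**(a) Stability.** Local balancing is stable on every input for which any algorithm, online or offline, is stable. This holds for routing and for load balancing, with any number of commodities and arbitrary link changes (Corollary 1). It follows from a general result on agents who control a common backlog (Proposition 1), which also applies when they cannot observe it (Proposition 2).

**(b) Necessity of exponential buffers.** Our bounds are exponential in the number of nodes. No online algorithm avoids this, even if it is centralized and randomized. Two commodities suffice for routing (Proposition 3), and three job types suffice for load balancing (Proposition 4). By contrast, polynomial bounds are known for one destination [10], and for fixed networks with spare capacity [2].

For agents who cannot observe the backlog, we use the scheme of Koshal, Nedić and Shanbhag [16] for aggregative games. There, each agent adds its own increments to a local estimate and exchanges estimates in a way that conserves their sum. Its decisions are then those of a fully informed agent, up to an error controlled by the recent increments. Proposition 2 uses this scheme with the backlog as the aggregate. In routing and load balancing each link reads the buffers at its endpoints, and the rule is the classical one. In [16] the errors vanish because the stepsizes do. Here they persist, and the new task is to show that they do not accumulate.

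For this we prove a robust, quantitative form of the perceptron cycling theorem (Lemma 4). That theorem, and the idea of arguing over the subspaces spanned by the updates, are due to earlier work [13]; see [4] for quantitative versions. The lower bound borrows the observation of Itai [15] that two-commodity flows can encode linear equations.

Several other results are close to ours. Sharifnassab, Tsitsiklis and Golestani [20] bound the fluctuations of Max-Weight around constant-rate fluid solutions. Andrews and Zhang [7] stabilize a critically loaded wireless server by imitating a feasible schedule for each past window. They also show that Max-Weight can have exponential queues where another algorithm has polynomial ones [8]. Our lower bound applies to all algorithms, and it uses an adversary constrained by bursts rather than by windows. Load balancing under random arrivals [3, 12, 17] is a separate line of work.

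Section 2 gives the model. Section 3 presents the algorithm and proves stability, and Section 4 proves the lower bound. Section 5 contains extensions, and Section 6 concludes.

We write $\|\cdot\|$ for the Euclidean norm, and $\|\cdot\|_1$, $\|\cdot\|_\infty$ for the other usual norms. The sign of a vector is taken coordinatewise.

## 2 Problem Formulation and Background

### 2.1 Formulation and Examples

There are $N$ agents. At step $k=0,1,\dots$, the adversary gives agent $i$ an increment $a_i^k\in\mathbb R^m$ and a finite nonempty *menu* $K_i^k\subset\mathbb Z^m$. The agent selects an action $x_i^k\in K_i^k$. The *backlog* is the aggregate

$$q^{k+1}=q^k+\sum_{i=1}^N\big(a_i^k+x_i^k\big),\qquad q^0=0. \tag{1}$$

The goal is to keep $q^k$ bounded. A choice of one action for each agent is called a *profile*.

**Example 1 (Multicommodity routing).** A network has $n$ nodes and $N$ directed links, with parallel links allowed. There are $C$ commodities, each with a destination. Node $P$ has a buffer for each commodity $c$ whose destination is not $P$, so $m\le nC$. Let $e_{Pc}$ be the unit vector of that buffer, and put $e_{Pc}=0$ if $P$ is the destination of $c$.

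The agents are the links, and $\sum_i a_i^k\ge0$ counts the injected packets. An absent link has menu $\{0\}$. A present link $(P,R)$ may idle, which is action $0$, or send one packet of a commodity $c$ buffered at $P$, which is action $e_{Rc}-e_{Pc}$. An algorithm may send only packets that are in the buffer at the start of the step.

**Example 2 (Load balancing).** There are $n$ nodes, $N$ undirected edges and $C$ job types. The adversary adds and removes jobs, and a removal from an empty pile is recorded as a debt. A present edge $\{P,R\}$ may move one job in either direction, so its menu consists of $0$ and the vectors $\pm(e_{Rc}-e_{Pc})$. Here $q_{Pc}$ is the load of type $c$ at $P$ minus the network average for that type. Moves conserve the averages, so (1) holds with centered increments.

**Example 3 (Source routing).** A fixed network has $n$ nodes and $m$ links, and each packet must be given its entire path when it is injected [5]. The backlog has one coordinate per link, and $a_i^k=0$. A *source agent* handles at most one packet per step. Its menu consists of the incidence vectors of the simple paths for that packet, or is $\{0\}$ if there is no packet. Each link also has an agent, which may either subtract one from its coordinate or do nothing. A source does not observe the backlog of distant links.

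### 2.2 Feasibility Conditions and Assumptions

**Assumption 1.** For some $L\ge1$, any two elements of a menu are at distance at most $L$.

One can take $L=2$, $L=3$ and $L=\sqrt{2n}$ in the three examples.

**Assumption 2.** There are *reference actions* $\tilde x_i^k\in\operatorname{conv}K_i^k$ such that the sequence

$$z^{k+1}=z^k+\sum_{i=1}^N\big(a_i^k+\tilde x_i^k\big),\qquad z^0=0,$$

satisfies $\|z^k\|_\infty\le B$ for all $k$.

The reference actions may depend on the future, and the agents know neither them nor $B$. Assumption 2 is necessary for stability, because any stable run provides reference actions.

It also covers the standard path-based model. Call an input *rate-one with burst $b$* if each packet can be given a simple path to its destination so that the following holds for every link and time interval. The number of packets injected in the interval whose paths use the link is at most $b$ plus the number of steps in the interval at which the link is present.

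**Lemma 1.** *A rate-one input with burst $b$ satisfies Assumption 2, with $B=Nb$ in Example 1 and $B=b$ in Example 3.*

*Proof.* When a packet is injected, add a request to a list at each link of its path. At each step, every present link with a nonempty list deletes one request. Looking back to the last time a list was empty shows that it holds at most $b$ requests after each step.

In Example 3, let the reference use these paths and subtract one for each deletion. Then $z^k$ is the vector of list lengths. In Example 1, let each link send the commodity of the deleted request. The moves along a path cancel the injection. Hence $z^k$ is the sum of $e_{Pc}-e_{Rc}$ over all listed requests, where $(P,R)$ is the link and $c$ is the commodity. ∎

## 3 Distributed Algorithm

### 3.1 Outline of Algorithm

For $\gamma\ge0$, we call a run *$\gamma$-greedy* if

$$(x_i^k-x)^Tq^k\le\gamma\qquad\text{for all }i,\ k\text{ and }x\in K_i^k. \tag{2}$$

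In Examples 1 and 2, a link can achieve (2) by looking at its endpoints. Fix a threshold $\Delta$ that is at least the largest out-degree in Example 1, and at least $1$ in Example 2. *Local balancing* selects the available move with the largest drop $q_{Pc}-q_{Rc}$, and makes it if that drop is at least $\Delta$. This rule is $\Delta$-greedy. In Example 1, a buffer that is asked to send holds at least $\Delta$ packets, so it can serve all of its links.

When the backlog cannot be observed, we use the estimates of [16]. Agent $i$ starts with $v_i^0=0$ and computes

$$\hat v_i^k=\sum_{j=1}^Nw_{ij}(k)v_j^k,\qquad x_i^k\in\arg\min_{x\in K_i^k}x^T\hat v_i^k,\qquad v_i^{k+1}=\hat v_i^k+a_i^k+x_i^k. \tag{3}$$

The next assumption is needed only for (3).

**Assumption 3.** The agents communicate over undirected graphs whose union over any $Q$ consecutive steps is connected. The matrices $W(k)=[w_{ij}(k)]$ are doubly stochastic. For some $\delta>0$, we have $w_{ij}(k)\ge\delta$ if $j=i$ or $j$ is a neighbor of $i$, and $w_{ij}(k)=0$ otherwise. Finally, $\|a_i^k+x\|\le\Gamma$ for all $i$, $k$ and $x\in K_i^k$.

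### 3.2 Preliminary Results

Let $\Phi(k,s)=W(k)\cdots W(s)$. We quote the following standard bound.

**Lemma 2** ([16, Lemma 1]; see also [19]). *Under Assumption 3, $|[\Phi(k,s)]_{ij}-1/N|\le\theta\beta^{k-s}$ for all $k\ge s$ and all $i,j$, where $\theta=(1-\frac{\delta}{4N^2})^{-2}$ and $\beta=(1-\frac{\delta}{4N^2})^{1/Q}$.*

The next lemma is the tracking argument of [16] for increments that do not diminish.

**Lemma 3.** *Under Assumption 3, the iterates (3) satisfy*

$$\sum_{i=1}^N v_i^k=q^k,\qquad \|N\hat v_i^k-q^k\|\le\frac{N^2\theta\Gamma}{1-\beta}.$$

*Proof.* The columns of $W(k)$ sum to one, so $\sum_iv_i^k$ obeys recursion (1). Unrolling (3) gives

$$N\hat v_i^k-q^k=N\sum_{s=1}^k\sum_{j=1}^N\Big([\Phi(k,s)]_{ij}-\frac1N\Big)\big(a_j^{s-1}+x_j^{s-1}\big).$$

Now apply Lemma 2. ∎

Our main tool shows that errors of bounded size do not accumulate.

**Lemma 4.** *Let $L\ge1$ and $E>0$, and let $D$ be the set of vectors in $\mathbb Z^m$ of norm at most $L$. Suppose $r^0=0$ and, for each $k$, the difference $r^{k+1}-r^k$ is a nonnegative combination of vectors $d\in D$ satisfying $d^Tr^{k+1}\le E$. Then*

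$$\|r^k\|\le \frac EL\,(3L)^m\qquad\text{for all }k.$$

*Proof.* Call a subspace a *flat* if it is spanned by a subset of $D$. For a flat $S$, let $\operatorname{vol}(S)$ be the least volume of a parallelepiped spanned by a basis of $S$ taken from $D$, with $\operatorname{vol}(\{0\})=1$. The square of such a volume is a positive integer, being a Gram determinant. Hence $1\le\operatorname{vol}(S)\le L^{\dim S}$. Define

$$\rho(S)=\frac EL\cdot\frac{(3L)^{\dim S}}{\operatorname{vol}(S)},\qquad V(r)=\max_{S}\big\{\operatorname{dist}(r,S)^2+\rho(S)^2\big\},$$

where the maximum runs over the finitely many flats. We have $E/L\le\rho(S)\le(E/L)(3L)^m$. Also $V(r)\ge\|r\|^2$ and $V(0)=\max_S\rho(S)^2$. It therefore suffices to prove $V(r^{k+1})\le V(r^k)$.

Let $S$ attain the maximum at $r^{k+1}$. Write $r^{k+1}=p+u$ with $p\in S$ and $u\perp S$. Comparing $S$ with the flat $\{0\}$ gives $\|p\|\le\rho(S)$.

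Let $d$ be a vector used in the step. We claim that $u^Td\le0$. This is clear if $d\in S$. Otherwise put $g=\operatorname{dist}(d,S)\in(0,L]$ and $S'=S+\operatorname{span}(d)$. Appending $d$ to a basis of $S$ shows that $\operatorname{vol}(S')\le g\operatorname{vol}(S)$, and so

$$\rho(S')\ge\frac{3L}{g}\,\rho(S).$$

We also have $\operatorname{dist}(r^{k+1},S')^2=\|u\|^2-(u^Td)^2/g^2$. Since $S$ attains the maximum,

$$(u^Td)^2\ge g^2\big(\rho(S')^2-\rho(S)^2\big)\ge(9L^2-g^2)\rho(S)^2\ge8L^2\rho(S)^2 .$$

On the other hand,

$$u^Td=d^Tr^{k+1}-d^Tp\le E+L\rho(S)\le2L\rho(S).$$

These two inequalities force $u^Td<0$, which proves the claim.

It follows that $u^T(r^{k+1}-r^k)\le0$. The function $\operatorname{dist}(\cdot,S)^2$ is convex and has gradient $2u$ at $r^{k+1}$. Therefore

$$\operatorname{dist}(r^k,S)^2\ge\|u\|^2-2u^T(r^{k+1}-r^k)\ge\|u\|^2 .$$

Adding $\rho(S)^2$ gives $V(r^k)\ge V(r^{k+1})$. ∎

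### 3.3 Stability Theory

The following results hold for each input separately, so the adversary may be adaptive.

**Proposition 1.** *Let Assumptions 1 and 2 hold. Every $\gamma$-greedy run satisfies*

$$\|q^k\|_\infty\le B+(3L)^m\Big(\frac\gamma L+L(B+N)\Big)\qquad\text{for all }k. \tag{4}$$

*Proof.* Put $r^k=q^k-z^k$. The increments $a_i^k$ cancel, so

$$r^{k+1}-r^k=\sum_{i=1}^N(x_i^k-\tilde x_i^k).$$

This vector has norm at most $NL$. Since $\tilde x_i^k\in\operatorname{conv}K_i^k$, it is a nonnegative combination of vectors $d=x_i^k-x$ with $x\in K_i^k$. Each such $d$ is integral, so $\|d\|_1\le\|d\|^2\le L^2$. By (2),

$$d^Tr^{k+1}=d^Tq^k-d^Tz^k+d^T(r^{k+1}-r^k)\le\gamma+L^2B+L^2N .$$

Apply Lemma 4 with $E=\gamma+L^2(B+N)$, and use $\|z^k\|_\infty\le B$. ∎

**Proposition 2.** *Under Assumptions 1–3, algorithm (3) satisfies (4) with $\gamma=LN^2\theta\Gamma/(1-\beta)$.*

*Proof.* For $x\in K_i^k$ we have $(x_i^k-x)^T\hat v_i^k\le0$. Hence $(x_i^k-x)^Tq^k\le L\|q^k-N\hat v_i^k\|$, which is at most $\gamma$ by Lemma 3. Proposition 1 applies. ∎

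Taking $\gamma=\Delta$ in Proposition 1 answers the question posed in the introduction.

**Corollary 1.** *Under Assumption 2, local balancing is stable for any number of commodities and any sequence of graphs. For all $k$,*

$$\|q^k\|_\infty\le B+6^{nC}\big(\tfrac\Delta2+2B+2N\big)\quad\text{in Example 1},$$

$$\|q^k\|_\infty\le B+9^{nC}\big(\tfrac\Delta3+3B+3N\big)\quad\text{in Example 2}.$$

The source-routing algorithm of [5] uses spare capacity and increases the rate slightly. With tracked estimates, no increase is needed.

**Corollary 2.** *In Example 3, let the input be rate-one with burst $b$, and let Assumption 3 hold. Let $M$ be the bound of Proposition 2 with $B=b$, $L=\sqrt{2n}$ and $\Gamma=\sqrt n$. In any $t$ consecutive steps, algorithm (3) assigns at most $t+2M$ paths to each link.*

*Proof.* By Lemma 1 and Proposition 2, the link's coordinate changes by at most $2M$ over these steps. Its agent subtracts at most $t$. ∎

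## 4 A Lower Bound for Online Algorithms

We now show that the exponential factor in Corollary 1 cannot be removed. An online algorithm knows the network and all injections up to the current step, and it may use random coins.

### 4.1 Outline of Construction

We attach a price to each buffer and compare the value of the algorithm's backlog with that of the reference. The adversary tosses a coin that moves some prices slightly, and the reference plays well for the new prices. For a long time the injections are the same for both outcomes of the coin. This is possible with small buffers because the reference stores the difference between the outcomes in binary. The prices follow a nearly unbiased random walk, so the algorithm cannot recover its losses later.

Fix $\ell\ge2$, and put $h=2\ell$ and $\varepsilon=2^{-h}$. The network has two commodities, and all links are always present.

**Value nodes.** These are, in order,

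$$Z,\quad U_0,\dots,U_h,\quad T_0,\dots,T_h,\quad H_1,\dots,H_\ell .$$

We also write $H_0=Z$, and we call $Z,U_0,T_0$ the *base nodes*. Let $\tau\in[0,1]$ and $j\in\{0,\dots,2^\ell\}$. Let $\omega_1,\dots,\omega_\ell$ be the $\ell$ lowest binary digits of $j$, least significant first. Define values by

$$\nu(Z)=0,\quad\nu(U_s)=2^{-s},\quad\nu(T_s)=2^{-s}\tau,\quad\nu(H_s)=\tfrac12\big(\nu(H_{s-1})+\omega_s\varepsilon\big).$$

Then $0\le\nu(H_s)\le\varepsilon$, and $\nu(H_\ell)=\varepsilon j/2^\ell$ whenever $j<2^\ell$.

**Gadgets.** A gadget $(P;A,A')$ has a child $P$ and parents $A,A'$. There are $6\ell$ gadgets:

- $(U_s;U_{s-1},Z)$ and $(T_s;T_{s-1},Z)$ for $1\le s\le h$, which are always *active*;
- $(H_s;H_{s-1},Z)$ for $1\le s\le\ell$, which is active when $\omega_s=0$;
- $(H_s;H_{s-1},U_h)$ for $1\le s\le\ell$, which is active when $\omega_s=1$.

Every non-base value node is the child of exactly one active gadget. Its parents in that gadget precede it, and its value is the average of theirs.

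Each gadget has two *helper nodes* $X,X'$ of its own, and six ordered pairs:

| Type 1 | Type 2 | Type 3 |
|---|---|---|
| $(P,X)$ | $(X,X')$ | $(X,A)$ |
| $(X',A')$ | $(P,A)$ | $(P,X')$ |

**Links.** Each pair has its own *connector node*, with one link from each member of the pair to the connector. We add one extra pair $(H_\ell,T_h)$ of type 1, also with a connector. The link from $T_h$ to this connector is the *test link*.

Finally, there are two destinations. Every other node has three parallel links, called *drains*, to each destination. The network has $n=53\ell+6$ nodes and $O(n)$ links, and every out-degree is at most $n$.

**Prices.** Each node other than a destination has a position $u=(u_1,u_2)$ in the plane.

- A value node $P$ is at $(\nu(P),0)$.
- In a gadget whose nodes $P,A,A'$ have values $p,a,a'$, the helper $X$ is at $(p,\,p-a)$ and $X'$ is at $(a',\,a'-p)$.
- If the first member of a pair is at $(u_1,u_2)$, its connector is at $(u_1,1)$, $(1,u_2)$ or $(u_1-u_2-2,\,-2)$, for type 1, 2 or 3 respectively.

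Value and helper nodes lie in $[0,1]\times[-1,1]$. The price of buffer $(P,c)$ is $3+u_c(P)$, which lies in $[0,4]$. The two buffers located at the destinations have price $4$.

Write $\pi=\pi(\tau,j)$ for the price vector. The *gain* of an action $x$ is $-\pi^Tx$. An action is *optimal* if it has the largest gain in its menu.

### 4.2 Preliminary Results

**Lemma 5.** *The vector $\pi(\tau,j)$ is affine in $\tau$. Changing $j$ with $\tau$ fixed changes each price by at most $2\varepsilon$. For fixed $j<2^\ell$, the following hold.*

1. *Every link other than the test link has an action that is optimal for all $\tau$. On a drain, sending the commodity of its destination is such an action.*
2. *For each active gadget $(P;A,A')$, there are two choices of actions on its twelve links, both optimal for all $\tau$, whose sums differ by $2e_{P1}-e_{A1}-e_{A'1}$.*
3. *On the link from $H_\ell$ to the connector of the extra pair, idling and sending commodity 1 are both optimal. On the test link, the gains of idling, sending commodity 1 and sending commodity 2 are $0$, $\varepsilon(\tau-j/2^\ell)$ and $-1$.*

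*Proof.* The first two statements follow from the formulas, because $j$ affects only the values $\nu(H_s)\in[0,\varepsilon]$.

Call a pair of type 1, 2 or 3 *aligned* if its members have equal $u_1$, equal $u_2$, or equal $u_1-u_2$, respectively. In an active gadget we have $p-a=a'-p$, so all six pairs are aligned for every $\tau$.

Consider a link from a member $Y$ of an aligned pair to its connector $R$. The gains of sending commodities 1 and 2 are

$$\big(0,\ u_2(Y)-1\big),\qquad\big(u_1(Y)-1,\ 0\big),\qquad\big(u_2(Y)+2,\ u_2(Y)+2\big)$$

for types 1, 2 and 3. Thus two actions are optimal for all $\tau$. They are commodity 1 and idling for type 1, commodity 2 and idling for type 2, and the two commodities for type 3. Put

$$f_1(Y)=e_{Y1},\qquad f_2(Y)=e_{Y2},\qquad f_3(Y)=e_{Y1}-e_{Y2}.$$

For type $t$, the two optimal actions differ by $f_t(R)-f_t(Y)$. Switching the two links of a pair $(Y,Y')$ in opposite senses therefore changes the sum of their actions by $f_t(Y)-f_t(Y')$. Adding over the six pairs gives

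$$\begin{aligned}&(e_{P1}-e_{X1})+(e_{X'1}-e_{A'1})+(e_{X2}-e_{X'2})+(e_{P2}-e_{A2})\\&\quad+(e_{X1}-e_{X2}-e_{A1}+e_{A2})+(e_{P1}-e_{P2}-e_{X'1}+e_{X'2})=2e_{P1}-e_{A1}-e_{A'1}.\end{aligned}$$

This proves part 2. Part 3 follows by substituting the positions of $H_\ell$, $T_h$ and their connector.

For part 1, it remains to consider inactive gadgets and drains. In an inactive gadget, no price depends on $\tau$. On a drain, the commodity of the destination has nonnegative gain, and the other commodity has nonpositive gain because it would enter a buffer of price $4$. ∎

We now define the input and its reference schedule. Fix an integer $\mu\ge n$ and put $B=5\mu$. At step $0$, inject $\mu+2n$ packets into every buffer outside the destinations. No packet moves at this step, so $q^1=z^1$. From then on, let $\xi=z-z^1$ denote the reference's deviation from this level.

There follow $t^*=4^\ell/8$ *phases*, numbered from $0$. Let $j_0=2^{\ell-1}$, and let $\sigma_0,\sigma_1,\dots$ be independent uniform signs. If $j_t\in\{0,2^\ell\}$, phase $t$ is empty and $j_{t+1}=j_t$. Otherwise $j_{t+1}=j_t+\sigma_t$. Put

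$$\pi_t=\pi(j_t/2^\ell,\,j_t),\qquad\hat\pi_t=\pi(j_{t+1}/2^\ell,\,j_t).$$

A nonempty phase begins with $\xi=0$, uses the gadgets that are active for $j_t$, and has two parts.

**Concealed part.** At each step the adversary forms two profiles $x^-$ and $x^+$, which do not depend on $\sigma_t$. It injects the negative of the sum of $x^-$, and the reference plays $x^{\sigma_t}$. Let $\eta$ be the running total of the sum of $x^+$ minus the sum of $x^-$. Thus $\xi=0$ if $\sigma_t=-1$, and $\xi=\eta$ if $\sigma_t=+1$. There are two kinds of step.

- *Carry.* If $|\eta_{P1}|=2$ at some non-base value node, take the first such node $P$ and its active gadget $(P;A,A')$. Use Lemma 5(2) to subtract $\operatorname{sign}(\eta_{P1})(2e_{P1}-e_{A1}-e_{A'1})$ from $\eta$.
- *Test.* Otherwise, if fewer than $\mu2^h$ tests have occurred in this phase, use the two links of the extra pair. In $x^-$, the link from $H_\ell$ sends commodity 1 and the test link idles. In $x^+$, these roles are exchanged. This adds $e_{H_\ell1}-e_{T_h1}$ to $\eta$.

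During a carry the test link idles. On all links not mentioned, both profiles use the action from Lemma 5(1). The concealed part ends when neither kind of step applies.

**Revealing part.** While $\xi\ne0$, the reference plays a profile that is optimal for $\hat\pi_t$ on every link, with each drain sending its own commodity. The adversary injects the negative of the sum of this profile, minus $\operatorname{sign}(\xi)$. This returns $\xi$ to zero.

After the last phase there are no injections, and the reference empties its buffers through the drains.

**Lemma 6.** *For every choice of signs, the phases are finite and all injections are nonnegative integers. The reference sends only packets that it holds, and its buffers never exceed $B$. The input is rate-one with burst $2nB$.*

*Proof.* View $\eta$ as a configuration of signed chips on the value nodes. A test puts a positive chip on $H_\ell$ and a negative chip on $T_h$. A carry moves two chips from a child to its parents, one to each. Chips of opposite signs can meet only at $Z$. Chips move only to earlier nodes, so the concealed part is finite.

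At a carry, each non-base parent holds at most one chip, because it precedes the chosen node. At a test, every non-base node holds at most one chip. Hence no non-base node ever holds more than two.

At most $\mu2^h$ chips reach $U_h$, and $U_{s-1}$ receives at most half as many as $U_s$. So $U_0$ receives at most $\mu$ chips, and the same holds for $T_0$. The entries of $\eta$ sum to zero, which gives $|\eta_{Z1}|\le\mu+6\ell$.

Thus $\|\xi\|_\infty\le\mu+n$. During the phases, each reference buffer outside the destinations therefore holds between $n$ and $2\mu+3n\le B$ packets. This is enough to serve all outgoing links.

Each such buffer is fed by at most two links and emptied by three drains. The sum of every profile used is therefore at most $-1$ in its coordinate, so the injections are nonnegative. The reference never uses the buffers at the destinations.

Finally, give each packet the path that it follows in the reference. Among the packets injected in $t$ consecutive steps, at most $t$ cross a given link during those steps. At most $2nB$ packets remain in the network afterwards. ∎

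### 4.3 Main Bound

**Proposition 3.** *Let $\ell\ge2$, $n=53\ell+6$, and $B=5\mu$ with $\mu\ge n$ an integer. On the fixed two-commodity network above, the random input satisfies Assumption 2 for every outcome. Every online routing algorithm, possibly centralized and randomized, satisfies*

$$\mathbb E\Big[\sup_k\|q^k\|_\infty\Big]\ge B\Big(\frac{2^\ell}{1600\,n}-1\Big). \tag{5}$$

*Proof.* Assumption 2 holds by Lemma 6. Let $r_t$ be the value of $q-z$ at the start of phase $t$, and let $r_{t^*}$ be its value after the last phase. Then $r_0=0$. Put $M=\mathbb E[\max_{t\le t^*}\|r_t\|_\infty]$. Let $\mathcal F_t$ be generated by $\sigma_0,\dots,\sigma_{t-1}$ and all of the algorithm's coins.

Suppose phase $t$ is nonempty. Injections cancel in $q-z$. Hence $\hat\pi_t^T(r_{t+1}-r_t)$ is the sum, over all steps of the phase and all links, of the reference's gain minus the algorithm's gain at prices $\hat\pi_t$. The reference plays optimally everywhere except possibly on the test link during the concealed part. All other terms are therefore nonnegative.

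During the concealed part the injections do not depend on $\sigma_t$, so the algorithm's actions are $\mathcal F_t$-measurable. By Lemma 5(3), the gains on the test link are $0$, $\sigma_t\varepsilon2^{-\ell}$ and $-1$. The algorithm's conditional expected gain on that link is thus at most zero at each step.

The reference gains zero on the test link at a carry. At a test, it gains $\varepsilon2^{-\ell}$ if $\sigma_t=+1$ and zero otherwise. There are $\mu2^h=\mu/\varepsilon$ tests, so

$$\mathbb E\big[\hat\pi_t^T(r_{t+1}-r_t)\mid\mathcal F_t\big]\ge\mu2^{-\ell-1}. \tag{6}$$

Prices are affine in $\tau$, so $\mathbb E[\hat\pi_t\mid\mathcal F_t]=\pi_t$. There are at most $2n$ buffers, so Lemma 5 gives $\|\pi_{t+1}-\hat\pi_t\|_1\le4n\varepsilon$. Combining these facts with (6), we obtain for every $t<t^*$

$$\mathbb E[\pi_{t+1}^Tr_{t+1}]\ge\mathbb E[\pi_t^Tr_t]+\mu2^{-\ell-1}\,\mathbb P(\text{phase }t\text{ is nonempty})-4n\varepsilon M. \tag{7}$$

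By Kolmogorov's inequality, the walk $j_t$ reaches $0$ or $2^\ell$ within $t^*$ steps with probability at most $t^*/4^{\ell-1}=1/2$. Each phase is therefore nonempty with probability at least $1/2$. Summing (7), and using $t^*\varepsilon=1/8$, gives

$$\mathbb E[\pi_{t^*}^Tr_{t^*}]\ge\frac{\mu2^\ell}{32}-\frac n2M. \tag{8}$$

The left side is at most $8nM$, because prices lie in $[0,4]$. Hence $M\ge\mu2^\ell/(272n)=B2^\ell/(1360n)$. Since $\|q\|_\infty\ge\|q-z\|_\infty-B$, inequality (5) follows. ∎

Isolated nodes and unused commodities can be added freely. Corollary 1 and Proposition 3 therefore determine the order of the exponent.

**Corollary 3.** *Fix $C\ge2$. Consider networks with $n$ nodes and at most $n^2$ links, and let $B\ge5n$. The best worst-case buffer bound achievable online under Assumption 2 is $B\,2^{\Theta(n)}$. Local balancing achieves this order.*

## 5 Generalizations and Extensions

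### 5.1 Load Balancing with Three Job Types

The stability proof of [9] stops at two job types. With three types, exponential imbalance becomes unavoidable.

**Proposition 4.** *Let $\ell$, $n$ and $B$ be as in Proposition 3. There are a fixed undirected network with at most $n$ nodes and a random input with three job types, satisfying Assumption 2, on which every online algorithm for Example 2 obeys (5).*

*Proof.* Delete the destinations and drains from the network of Section 4, and make the other links undirected. Put $u_3=0$. Price type $c$ at $u_c(P)+2$ when $P$ is a value or helper node, and at $u_c(P)$ when $P$ is a connector.

Identify moving a job of type 1, 2 or 3 toward the connector with sending commodity 1, sending commodity 2, or idling, respectively. Each of these moves gains exactly $2$ more than its counterpart, whose gain is at least $-2$. The three moves thus have nonnegative gains, and the reverse moves have nonpositive gains. Consequently, every optimal action of Section 4 remains optimal.

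Run the same phases without step $0$. The adversary may now remove jobs, so it can cancel any profile without drains. Every profile moves one job toward the connector on each edge. The concealed deviation is therefore $\eta$ in type 1, zero in type 2, and $-\eta$ in type 3. The revealing part removes it as before. All reference loads stay within $\mu+n$ of their initial common value, and hence within $2(\mu+n)\le B$ of their averages.

On the test edge, the algorithm's conditional expected gain is at most $2$ at each concealed step. The reference gains $2$ more than before. The prices of type 3 are constant. Thus (6)–(8) remain valid.

There are at most $3n$ prices, each of absolute value at most $3$, so the left side of (8) is at most $9nM$. This gives $M\ge B2^\ell/(1520n)$. The two runs have the same averages, so $q-z$ is unaffected by centering, and (5) follows. ∎

### 5.2 Extensions of the Model

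*Inexact heights.* Condition (2) allows any bounded error in the weights. Stale or rounded heights only increase $\gamma$, provided that their error is bounded.

*Divisible traffic.* Suppose the menu of agent $i$ at step $k$ is scaled by a real capacity in $[0,1]$, and (2) holds for the unscaled actions. Then $r^{k+1}-r^k$ is still a nonnegative combination of the same integer vectors, and Proposition 1 is unchanged.

*Interference.* A single agent may have as its menu all permitted sets of simultaneous transmissions, with bounded integer rates. Proposition 1 then applies to every schedule whose weight is within a constant of the maximum. Some restriction on the rates is necessary, since infinite rate sets can rule out stability altogether [7].

## 6 Summary and Conclusions

We have shown that local balancing is stable at critical load for any number of commodities and any sequence of graphs. Stability also holds when agents know the backlog only through estimates that conserve its total. For each fixed number $C\ge2$ of commodities, the worst-case buffer size of the best online routing algorithm is $B\,2^{\Theta(n)}$, and local balancing attains this order.

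Two quantitative questions remain. We have not determined how the exponent depends on $C$ when $C$ grows with $n$. In addition, the lower bound conceals each coin for exponentially many steps, so it does not address adversaries that must be feasible within every short window.
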